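# Murphy's law for the birational geometry of $\overline M_{0,n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every iterated blow-up of projective space along smooth geometrically irreducible centres defined over $\mathbb Q$ is a rational contraction of $\overline M_{0,n}$ for large $n$. The condition on the field of definition is necessary. The Cox ring of such a variety is a Veronese subring of that of $\overline M_{0,n}$, and its pseudoeffective cone is a linear section of that of $\overline M_{0,n}$. The same universality holds for toric varieties blown up at one point. We apply this to Zahariuc's question on degenerations of toric varieties to $\mathbb G_a^d$-varieties.

## 1. Introduction

Zahariuc [Z] degenerated the Losev–Manin space to a compactification of a vector group, and asked which toric varieties $X$ degenerate in this way. We show in §7 that the answer is governed by linear systems on the blow-up $\mathrm{Bl}_eX$ at the identity of the torus. For Losev–Manin spaces, these blow-ups have essentially the birational geometry of $\overline M_{0,n}$ [CT]. The main purpose of this paper is to show that this geometry is universal, in the spirit of Vakil's Murphy's law [V].

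**Previous results.** Hu and Keel [HK] asked whether $\overline M_{0,n}$ is a Mori dream space. It is not for $n\ge134$ by Castravet–Tevelev [CT], and the bound was lowered to $13$ in [GK] and to $10$ in [HKL]. Its pseudoeffective cone is not polyhedral for $n\ge10$ by Castravet–Laface–Tevelev–Ugaglia [CLTU], for $n\ge 8$ by Mullane [Mu], and for $n=7$ by Braun [Br]. Braun also found a plane section of the cone whose boundary meets a conic in a Cantor set.

Each of these results rests on special examples. The strongest general statement I know is that every $\mathrm{Bl}_eX$ is a rational contraction of some $\overline M_{0,n}$ [CT, CLTU]. It leaves open which varieties, rings and cones occur in either family.

**Rational contractions.** Let $f:W\dashrightarrow Y$ be a dominant map of normal projective varieties, with a resolution $(p,q):\widetilde W\to W\times Y$, and put $f^*=p_*q^*$. We call $f$ a *rational contraction* if
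$$H^0(Y,D)=H^0(W,f^*D)\qquad\text{for every Cartier divisor }D\text{ on }Y.$$
This is the notion of [HK, Definition 1.1], which requires $q_*\mathcal O(E)=\mathcal O_Y$ for all effective $p$-exceptional $E$. Indeed, $H^0(W,f^*D)=\bigcup_E H^0(Y,q_*\mathcal O(E)\otimes\mathcal O(D))$.

By this formula it suffices to test the multiples of one ample divisor, so the notion is stable under field extension. For a rational contraction, $f^*$ is injective on $\operatorname{Pic}Y$, since $f^*D\sim0$ forces both $D$ and $-D$ to have sections.

### New results

**Theorem 1.** *Let $Y$ be a normal projective variety over $\mathbb Q$ with a birational map $Y\dashrightarrow\mathbb P^d_{\mathbb Q}$ whose contracted prime divisors are all geometrically irreducible. For all large $n$ there is a rational contraction $f:\overline M_{0,n}\dashrightarrow Y$ such that an $\mathbb R$-Cartier divisor $D$ on $Y$ is pseudoeffective if and only if $f^*D$ is. The same holds with $\overline M_{0,n}$ replaced by $\mathrm{Bl}_eX$, for some smooth projective toric variety $X$.*

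For smooth $Y$, the Cox ring of $Y$ is therefore a Veronese subring of $\operatorname{Cox}(\overline M_{0,n})$, and $\overline{\operatorname{Eff}}(Y)$ is a linear section of $\overline{\operatorname{Eff}}(\overline M_{0,n})$. The arithmetic hypothesis is sharp in the following sense.

**Theorem 2.** *Let $Y$ be a smooth complex projective variety.*

1. *Suppose $\pi:Y\to\mathbb P^d$ is a birational morphism. Then $Y$ is a rational contraction of some $\overline M_{0,n}$ if and only if, after a projective change of coordinates, $\pi$ and each of its exceptional prime divisors are defined over $\mathbb Q$.*
2. *Suppose $\dim Y=2$. Then $Y$ is a rational contraction of some $\overline M_{0,n}$ if and only if it is obtained from $\mathbb P^2_{\mathbb Q}$ or a split Hirzebruch surface by successively blowing up $\mathbb Q$-points.*

For example, the blow-up of $\mathbb P^2$ at a finite set occurs exactly when the set is projectively equivalent to a subset of $\mathbb P^2(\mathbb Q)$.

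**Theorem 3.** *In each statement below, one can take $W=\overline M_{0,n}$ for all large $n$, or $W=\mathrm{Bl}_eX$ for a suitable smooth projective toric variety $X$.*

1. *Let $\mathfrak p_1,\dots,\mathfrak p_r$ be the ideals of distinct geometrically integral proper subvarieties of $\mathbb P^d_{\mathbb Q}$. There are line bundles $L_0,\dots,L_r$ on $W$ and a graded isomorphism*
$$\bigoplus_{a,m_i\ge0}\big(\mathfrak p_1^{(m_1)}\cap\dots\cap\mathfrak p_r^{(m_r)}\big)_a\cong\bigoplus_{a,m_i\ge0}H^0(W,L_0^a\otimes L_1^{m_1}\otimes\dots\otimes L_r^{m_r}).$$
2. *Let $G\subset GL_d$ be generated by finitely many $\mathbb Q$-subgroups isomorphic to $\mathbb G_a$ or $\mathbb G_m$; any unipotent $\mathbb Q$-subgroup qualifies. Then $\mathbb Q[x_1,\dots,x_d]^G\cong\bigoplus_{m\geq 0}H^0(W,L^m)$ as graded rings, for some line bundle $L$ on $W$.*
3. *Any geometrically integral variety over $\mathbb Q$ is dominated by a prime divisor $\Gamma\subset W$ with $h^0(m\Gamma)=1$ for all $m\ge0$.*

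**Corollary 4.** *For all large $n$:*

1. *A ten-dimensional linear section of $\overline{\operatorname{Eff}}(\overline M_{0,n})$ is a circular cone.*
2. *Some line bundle on $\overline M_{0,n}$ is pseudoeffective, but none of its positive powers has a nonzero section.*
3. *No algorithm decides, given $L_0,\dots,L_r\in\operatorname{Pic}\overline M_{0,n}$, whether $h^0(L_0\otimes L_1^{a_1}\otimes\dots\otimes L_r^{a_r})=1$ for some integers $a_i$.*

The application to Zahariuc's question is Theorem 5 in §7. All results are in characteristic zero. We do not try to make $n$ small, and we do not claim that our contractions factor as a small modification followed by a morphism.

**Method.** We regard a variety as the set of valuations given by its prime divisors. By adjoining variables, we replace complicated valuations by simpler ones without changing any space of sections. In §4, four alternating additive and multiplicative substitutions turn valuations with unirational residue field into boundary divisors of $\overline M_{0,n}$. In §5, norm forms and Belyi's trick reduce the general case to that one.

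## 2. Systems of valuations

A *valuation* of a function field $K/\mathbb Q$ means a divisorial valuation, that is, the order of vanishing along a prime divisor on a normal model. Equivalently, it is a discrete valuation trivial on $\mathbb Q$ whose residue field $\kappa(v)$ has transcendence degree $\operatorname{trdeg}K-1$. We identify proportional valuations, and normalize the value group to $\mathbb Z$ when it matters.

The restriction of a valuation to a subfield is a valuation or is trivial. The *Gauss extension* of $v$ to $K(y_1,\dots,y_p)$ sends a polynomial to the least value of its coefficients. Its residue field is $\kappa(v)(y)$.

Call $v$ *absolutely irreducible* if $\mathbb Q$ is algebraically closed in $\kappa(v)$. Call it *unirational* if $\kappa(v)$ embeds in a purely transcendental extension of $\mathbb Q$. Gauss extension preserves both properties.

Let $\operatorname{Div}Y$ denote the set of prime divisors of a normal variety $Y$, viewed as valuations. A *system* $(K,S)$ is a set $S$ of valuations of $K$ that differs by a finite set from $\operatorname{Div}Y$, for a normal model $Y$ of $K$. For a finitely supported function $D:S\to\mathbb Z$, put
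$$H^0(S,D)=\{F\in K: v(F)+D(v)\ge0\text{ for all }v\in S\}.$$

**Definition 2.1.** Let $0\ne g\in K[y]=K[y_1,\dots,y_p]$. A finite set $T$ of valuations of $K(y)$, trivial on $K$, *controls* $g$ if there is an integer $C$ with the following property. Whenever $m\ge0$ is an integer and $F\in K[y,1/g]$ satisfies $w(F)\ge-m$ for all $w\in T$, the function $g^{Cm}F$ is a polynomial and $\deg F\le Cm$.

**Definition 2.2.** A system $(K',S')$ is an *elementary cover* of $(K,S)$ if $K'=K(y_1,\dots,y_p)$ is purely transcendental and:

- **(a)** every $v\in S$ extends to some $v'\in S'$;
- **(b)** some $g\in K[y]$ is controlled by a subset of $S'$, and $\operatorname{ord}_h\in S'$ for every irreducible $h\in K[y]$ not dividing $g$.

The case $p=0$ simply enlarges $S$. A *cover* is a finite chain of elementary covers.

In any cover, every $v\in S$ extends to a member of $S'$, and
$$F\in K',\quad w(F)\ge0\text{ for all }w\in S'\text{ trivial on }K\quad\Longrightarrow\quad F\in K.\tag{$*$}$$
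For an elementary cover, $(*)$ is the case $m=0$ of Definition 2.1. For a chain, descend one step at a time, using (a) to transfer the inequalities.

Our main technical result is the following.

**Theorem 2.3.** *Let $V$ be a finite set of absolutely irreducible valuations of $\mathbb Q(\mathbb P^d)$. The system $\operatorname{Div}\mathbb P^d\cup V$ is covered by $\operatorname{Div}\mathrm{Bl}_eX$ for some smooth projective toric $X$, and by $\operatorname{Div}\overline M_{0,n}$ for all large $n$.*

It is proved in §§3–5. First we record what covers preserve.

**Proposition 2.4.** *Let $W$ be smooth and projective, and suppose $\operatorname{Div}W$ covers $(K,S)$.*

1. *If $S\supset\operatorname{Div}\mathbb P^d$, there is a homomorphism $D\mapsto D'$, from finitely supported functions $S\to\mathbb Z$ to divisors on $W$, such that $H^0(W,D')=H^0(S,D)$ inside $\mathbb Q(W)$.*
2. *If $S=\operatorname{Div}Y$ with $Y$ normal and projective, then $f:W\dashrightarrow Y$ is a rational contraction. An $\mathbb R$-Cartier divisor $D$ on $Y$ is pseudoeffective if and only if $f^*D$ is.*

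*Proof.* Let $H$ be a Cartier divisor on a projective model of $K$, and $w$ a valuation of an extension field. Write $H(w)$ for the value of $w$ on a local equation of $H$ at the centre of $w$. It is zero if $w$ is trivial on $K$. Every section $F$ of $H$ satisfies $w(F)+H(w)\ge0$.

(1) Let $H$ be the restriction of $D$ to $\operatorname{Div}\mathbb P^d$. For $w\in\operatorname{Div}W$, put $D'(w)=kD(v)$ if $w|_K=kv$ with $v\in S$ and $k>0$. Otherwise put $D'(w)=H(w)$. Then $H^0(S,D)\subset H^0(W,D')$. Conversely, a section of $D'$ lies in $K$ by $(*)$, and it lies in $H^0(S,D)$ because every $v\in S$ extends.

(2) The same argument, with $(f^*D)(w)=D(w)$, shows that $f$ is a rational contraction. Clearly $f^*$ preserves pseudoeffectivity.

For the converse, say that $D$ is *pseudoeffective on* a system in the chain if there is a finitely supported function $B\ge0$ with the following property. For each $\varepsilon>0$ there are $m\ge1/\varepsilon$ and $F\ne0$ such that
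$$w(F)+mD(w)\ge-m\varepsilon B(w)\qquad\text{for all }w\text{ in the system}.$$
On $\operatorname{Div}W$ and $\operatorname{Div}Y$ this is the usual pseudoeffectivity of $f^*D$ and of $D$. It suffices to show that the property descends along an elementary cover $(K(y),S')$ of $(K,S)$.

For $P\in K[y]$, let $\operatorname{lc}P\in K$ be its lexicographic leading coefficient. We claim that there are constants $c_v\ge0$, zero for almost all $v\in S$, such that
$$v'(P)\le v'(\operatorname{lc}P)+c_v\deg P\qquad\text{for all }P\neq 0.\tag{2.1}$$
Almost all members of $S'$ are prime divisors on $Y_0\times\mathbb A^p$, where $Y_0$ is a model of $K$. So almost every $v'$ is a Gauss extension, and $c_v=0$ works for it.

For the remaining $v$, induction reduces (2.1) to $p=1$. Extend $v'$ to $\overline K(y)$. The numbers $v'(y-\alpha)$, for $\alpha\in\overline K$, are bounded above. Otherwise $\overline K$ would be dense in $\overline K(y)$, so $\kappa(v')$ would be algebraic over $\kappa(v)$, contradicting the transcendence degrees. Factoring $P$ now gives (2.1).

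Take $B,\varepsilon,m,F$ as above for $S'$, with $B$ integer valued, and put $k=\lceil m\varepsilon\rceil\le2m\varepsilon$. The function $D$ vanishes on valuations trivial on $K$. Hence there is a polynomial $h$, depending only on $B$, with $h^kF\in K[y,1/g]$. The values of $h^kF$ on the controlling set are at least $-C_1k$. Therefore $P=(g^{C_2}h)^kF$ is a polynomial of degree at most $C_3k$. The constants $C_i$ are independent of $\varepsilon,m,F$. By (2.1),
$$v'(\operatorname{lc}P)+mD(v')\ge-k\big(B(v')+|v'(g^{C_2}h)|+c_vC_3\big).$$
The expression in parentheses is a fixed finitely supported function of $v$. So $D$ is pseudoeffective on $S$. ∎

## 3. Approximation

**Lemma 3.1 (stability).** *Let $\iota:\mathbb Q(x_1,\dots,x_d)\to(E,w)$ be an embedding into a discretely valued field, with $v=w\circ\iota$ divisorial. There is $N$ such that $w\circ\iota'=v$ for every embedding $\iota'$ into a valued extension of $E$ satisfying $w(\iota'x_i-\iota x_i)\ge N$ for all $i$.*

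*Proof.* The valuation ring $\mathcal O_v$ is the localization of a subring $A=\mathbb Q[f_1,\dots,f_s]$ at a prime. We may take the $f_j$ nonzero and $f_1$ a uniformizer. For large $N$, continuity gives $w(\iota'f_j/\iota f_j-1)>0$ for all $j$. Then $\iota$ and $\iota'$ agree on $A$ modulo the maximal ideal of $w$. So $\iota'$ sends units of $\mathcal O_v$ to units, and it gives $f_1$ the same value as $\iota$ does. ∎

**Passing to the cone.** Let $K=\mathbb Q(x_1,\dots,x_d)$ and $\widetilde K=\mathbb Q(\xi_0,\dots,\xi_d)=K(\xi_0)$, where $x_i=\xi_i/\xi_0$. Let $w_0$ be the order at the origin of $\mathbb A^{d+1}$, and let $w_\infty=-\deg$. Both are unirational and trivial on $K$, and together they control $\xi_0$. Hence, for **any** choice $\widetilde V$ of extensions of the members of $V$,
$$\operatorname{Div}\mathbb A^{d+1}\cup\{w_0,w_\infty\}\cup\widetilde V\quad\text{is an elementary cover of}\quad\operatorname{Div}\mathbb A^d\cup V.\tag{3.1}$$

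**Lemma 3.2.** *Let $v$ be a valuation of $K$ and let $g\in\mathbb Q[y]$ be irreducible. Suppose $\kappa(v)$ embeds in the function field of $\{g=0\}$. Then there are $\psi_0,\dots,\psi_d\in\mathbb Z[y]$ and $N$ such that, under the substitution*
$$\xi_i=\psi_i(y)+g(y)^Na_i,$$
*the valuation $\operatorname{ord}_g$ of $\mathbb Q(y,a_0,\dots,a_d)$ restricts to $v$ on $K$.*

*Proof.* By Cohen's theorem, the completions of $K$ at $v$ and of $\mathbb Q(y)$ at $g$ are Laurent series fields over their residue fields. So $K$ has a valuation-preserving embedding $\iota$ into the second completion. Choose $\psi_i/\psi_0$ close to $\iota(x_i)$, and then take $N$ large. Apply Lemma 3.1 in the completion of $\mathbb Q(y,a)$ at $g$. ∎

## 4. Unirational valuations

In this section we show that $\operatorname{Div}\mathbb A^d\cup V$ has the covers asserted in Theorem 2.3 when every member of $V$ is unirational.

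For $0\ne\rho\in\mathbb Z^r$, the *toric* valuation $w_\rho$ of $\mathbb Q(u_1,\dots,u_r)$ sends $\sum c_\alpha u^\alpha$ to $\min\{\langle\rho,\alpha\rangle:c_\alpha\ne0\}$. A *shifted* valuation is defined in the same way, in the coordinates $u_l-1$. Equivalently, it is $\operatorname{ord}_t$ after a substitution $u_l=1+t^{n_l}\eta_l$, with $n_l\in\mathbb Z$ and independent variables $\eta_l$.

A *binomial* valuation is the restriction of a shifted valuation along a surjective homomorphism of tori. It is thus computed by substituting algebraically independent Laurent monomials in the quantities $1+t^{n_l}\eta_l$.

### Step 0: arcs

For unirational $v$, Lemma 3.2 applies with $g=t$, one of the variables. By (3.1) we may therefore assume that the system is $\operatorname{Div}\mathbb A^{d+1}\cup V$, with each member of $V$ of the form
$$F\longmapsto\operatorname{ord}_tF(\varphi_0,\dots,\varphi_d),\qquad\varphi_i\in\mathbb Z[t^{\pm1},y]\text{ algebraically independent}.$$
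The valuations $w_0$ and $w_\infty$ have this form, with $\varphi_i=t^{\pm1}y_i$.

### Step 1: from arcs to binomial valuations

Choose $J\geq1$ so that every component of every arc can be written as $\varphi_i=\sum_{j=1}^J(m_{ij}-m'_{ij})$, where each term is $0$ or a monomial with coefficient $1$. Introduce variables $z_{ij},z'_{ij}$ and put
$$\xi_i=\sum_{j=1}^J(z_{ij}-z'_{ij}).$$
The kernel of this linear map has a basis of vectors of the form $\partial/\partial z_{ij}+\partial/\partial z'_{ij'}$. Complete $\xi$ to linear coordinates $(\xi,s)$ in which these vectors are the $\partial/\partial s_l$. The valuations $-\deg_{s_l}$ control $g=1$.

Given an arc, replace its zero terms by $t^N$, and substitute
$$z_{ij}=m_{ij}(1+t^Nc_{ij}),\qquad z'_{ij}=m'_{ij}(1+t^Nc'_{ij}),$$
with new variables $c,c'$. For large $N$, Lemma 3.1 shows that the resulting valuation of $\mathbb Q(z,z')$ extends the given one. These extensions, the valuations $-\deg_{s_l}$, and the prime divisors of affine $(z,z')$-space form an elementary cover.

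We check that each member which is not a prime divisor of the torus is binomial. Put $\tau=(1+t^{-1}\eta_0)^{-1}$, which has order one in $t$.

- For the extension of an arc, replace $t$ by $\tau$, each $y_l$ by $1+\eta_l$, and each variable $c$ or $c'$ by $(t/\tau)^N\eta$ with its own new variable $\eta$. This preserves $\operatorname{ord}_t$, because the residues of the images of $y,c,c'$ are algebraically independent. It turns $1+t^Nc$ into $1+t^N\eta$.
- For a coordinate hyperplane, send its coordinate to $\tau$ and the other coordinates to $1+\eta_l$.
- For $-\deg_{s_l}$, where $\partial/\partial s_l=\partial/\partial z+\partial/\partial z'$, substitute $z=1+t^{-1}\eta$ and $z'=z(1+t\eta')$. Send the other coordinates to independent quantities $1+\eta_k$. Then $z'-z$ has residue $\eta\eta'$. So the valuation is trivial on the field of translation invariants and negative on $z$, which identifies it as $-\deg_{s_l}$.

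We have reached a system $\operatorname{Div}\mathbb G_m^q\cup V$ with $V$ binomial.

### Step 2: from binomial to toric and shifted valuations

Each $v\in V$ is the restriction of a shifted valuation along a homomorphism $\pi_v:\mathbb T_v\to\mathbb G_m^q$. Consider
$$\mathbb G_m^r=\mathbb G_m^q\times\prod_v\mathbb T_v\longrightarrow\mathbb G_m^q,\qquad(u_0,(u_v))\longmapsto u_0\prod_v\pi_v(u_v).$$
The new function field is obtained by adjoining the coordinates $y$ of the tori $\mathbb T_v$. Their product is controlled by the order and the negative degree in each $y_l$, and these valuations are toric.

To extend $v$, use its given weights on the coordinates of $\mathbb T_v$ and a large weight $N$ on all other coordinates of $\mathbb G_m^r$. The other factors then contribute $1+O(t^N)$, so this shifted valuation extends $v$ by Lemma 3.1.

We obtain an elementary cover $\operatorname{Div}\mathbb G_m^r\cup V$ in which every member of $V$ is toric or shifted.

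### Step 3: from shifted valuations to one blown-up point

This step uses projection from $e$, as in [CT]. Adjoin a variable $s$ to $K=\mathbb Q(u)$, and put $z_i=s+(1-s)u_i$. Then $K(s)=\mathbb Q(s,z)$, and
$$u_i=\frac{z_i-s}{1-s},\qquad u_i-1=\frac{z_i-1}{1-s}.$$
Let $n_1,\dots,n_r$ be weights and choose $N>\max(0,n_1,\dots,n_r)$.

- For the toric valuation with $w(s)=N$ and $w(z_i)=n_i$, the leading term of $u_i$ is $z_i$. So it extends the toric valuation with weights $n_i$.
- For the toric valuation with $w(s)=-N$ and $w(z_i)=n_i-N$, the leading term of $u_i-1$ is $-z_i/s$. So it extends the shifted valuation with weights $n_i$.

Now consider the places of $K(s)/K$. The place $s=\infty$ is the hyperplane at infinity of $(s,z)$-space. It is toric and it controls $1$. The place $s=1$ is $\operatorname{ord}_e$, where $e=(1,\dots,1)$, because $(z_i-1)/(s-1)=1-u_i$. All other places, and the Gauss extensions of the prime divisors of $\mathbb G_m^r$, are prime divisors of
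$$\operatorname{Spec}\mathbb Q[u,s,(1-s)^{-1}]=\operatorname{Spec}\mathbb Q[z,s,(1-s)^{-1}].$$
Hence we have an elementary cover
$$\operatorname{Div}\mathbb G_m^{r+1}\cup\{w_{\rho_1},\dots,w_{\rho_k}\}\cup\{\operatorname{ord}_e\}.\tag{4.1}$$
It is contained in $\operatorname{Div}\mathrm{Bl}_eX$ for any smooth projective toric $X$ whose fan contains the rays $\rho_j$. For §7, note that $\operatorname{ord}_e$ is trivial on the field we started from.

### Step 4: to $\overline M_{0,n}$

This is a valuative form of the universality of Losev–Manin spaces in [CLTU].

List $\rho_1,\dots,\rho_k$, followed by $J$ copies of each standard basis vector of $\mathbb Z^{r+1}$ and $J$ copies of its negative. Here $J\ge1$ bounds the absolute values of the coordinates of the $\rho_j$. The list defines a surjection $\mathbb Z^p\to\mathbb Z^{r+1}$, hence a split surjection $\mathbb G_m^p\to\mathbb G_m^{r+1}$.

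The kernel is spanned by indicator vectors $\mathbf 1_A$ of subsets $A\subset\{1,\dots,p\}$. To see this, use the relations that cancel a copy of a basis vector against a copy of its negative, and those that cancel each $\rho_j$ against suitable copies. Modulo these relations, $\mathbb Z^p$ is generated by $r+1$ elements, so they span the kernel.

Let $y$ be coordinates on the kernel torus, for a chosen splitting. The valuations $w_{\pm\mathbf 1_A}$ bound all exponents of a Laurent polynomial in $y$, so they control $\prod y_l$. Each $w_{\rho_j}$ extends to a coordinate hyperplane. The valuation $\operatorname{ord}_e$ extends to $\operatorname{ord}_e$, since the map of tori is smooth.

Give $M_{0,p+3}$ the coordinates $(0,1,\infty,u_1,\dots,u_p)$. The birational morphism $\overline M_{0,p+3}\to(\mathbb P^1)^p$ shows that $\operatorname{Div}\mathbb G_m^p\subset\operatorname{Div}\overline M_{0,p+3}$. The valuations $w_{\mathbf 1_A}$ and $w_{-\mathbf 1_A}$ are the boundary divisors on which the points indexed by $A$ collide with $0$ and with $\infty$. The valuation $\operatorname{ord}_e$ is the boundary divisor on which all $u_i$ collide with $1$.

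So $\operatorname{Div}\overline M_{0,p+3}$ is an elementary cover of (4.1). Each forgetful map $\overline M_{0,n+1}\to\overline M_{0,n}$ is surjective with generic fibre $\mathbb P^1$, and gives a further elementary cover. This completes the unirational case.

## 5. Arbitrary absolutely irreducible valuations

The key is the following statement.

**Proposition 5.1.** *Let $\kappa$ be a function field of transcendence degree $\delta\ge1$ in which $\mathbb Q$ is algebraically closed. There is an irreducible polynomial $g$ over $\mathbb Q$, controlled by unirational valuations, such that $\kappa$ embeds in the function field of $\{g=0\}$.*

The polynomial $g$ will be a norm form. We need two lemmas. The first iterates the first step of Belyi's argument [Be].

**Lemma 5.2.** *Let $O\subset\mathbb A^l_{\mathbb Q}$ be a nonempty open set. There are nonempty open sets $U'\subset O$ and $U\subset\mathbb A^l$, and a finite étale map $U'\to U$, such that $\mathcal O(U')$ is free over $\mathcal O(U)$ and $\mathbb A^l\setminus U$ is a union of unirational hypersurfaces.*

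*Proof.* Let $k$ be a field of characteristic zero and $A\subset\overline k$ a finite Galois-stable set. There is a nonconstant $\beta\in k[s]$ whose critical values, and whose values on $A$, lie in $k$. This follows by induction on $|A|$. The polynomial $\beta_1=\prod_{a\in A}(s-a)$ has fewer than $|A|$ critical values, and we compose it with a polynomial that works for that smaller set.

We now induct on $l$, the case $l=0$ being trivial. We may assume $O=\{h\ne0\}$. Take $k=\mathbb Q(\mathbb A^{l-1})$, let $A$ be the set of roots of $h\in k[s]$, and let $c_1,\dots,c_r\in k$ be the resulting values of $\beta$.

For a small open set $O_0\subset\mathbb A^{l-1}$, the $c_i$ are regular and $\beta$ defines a finite free self-map of $O_0\times\mathbb A^1$. Over the complement of the graphs of the $c_i$, this map is étale and its source lies in $O$.

By induction choose $\gamma:U_1'\to U_1$ for $O_0$. Let $U$ be the complement in $U_1\times\mathbb A^1$ of the images of the graphs under the finite map $\gamma\times\mathrm{id}$. These images are unirational hypersurfaces. Take $U'$ to be the preimage of $U$ under $(\gamma\times\mathrm{id})\circ\beta$. ∎

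Let $L/M$ be a finite extension of function fields, with basis $\omega_1,\dots,\omega_r$ and Galois closure $\widetilde L$. Let $\Sigma$ be the set of $M$-embeddings $L\to\widetilde L$. The linear forms
$$a_\sigma=\sum_j\sigma(\omega_j)y_j\qquad(\sigma\in\Sigma)$$
are coordinates on $\mathbb A^r_{\widetilde L}$. For a valuation $\nu$ of $\widetilde L$ with rational values and for $\lambda\in\mathbb Z^\Sigma$, define a valuation of $\widetilde L(y)$ by
$$w_{\nu,\lambda}\Big(\sum_\mu c_\mu a^\mu\Big)=\min_\mu\big(\nu(c_\mu)+\langle\lambda,\mu\rangle\big).$$
It is divisorial, being a weighted Gauss extension with rational weights.

**Lemma 5.3.** *Let $\Omega=\mathbb Q(\zeta)((t))$, where $\zeta$ is a finite set of variables. Suppose $\nu$ is induced by $\operatorname{ord}_t$ through an embedding $\widetilde L\subset\overline\Omega$ with $M\subset\Omega$. If $\lambda$ is invariant under $\operatorname{Gal}(\overline\Omega/\Omega)$, then the restriction of $w_{\nu,\lambda}$ to $M(y)$ is unirational.*

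*Proof.* By Puiseux's theorem, $\widetilde L\subset\Lambda((t^{1/k}))$ for some $k$ and some finite Galois extension $\Lambda/\mathbb Q(\zeta)$. Its group $\Delta$ acts on coefficients, hence on $\Sigma$, and it preserves $\lambda$.

By Galois descent, the semilinear representation $\Lambda^\Sigma$ has a basis of invariant vectors. So there are independent linear forms $\ell_\sigma\in\Lambda[\zeta'_1,\dots,\zeta'_r]$ with $\gamma(\ell_\sigma)=\ell_{\gamma\sigma}$ for all $\gamma\in\Delta$. The substitution $a_\sigma=t^{\lambda_\sigma}\ell_\sigma$ embeds $\widetilde L(y)$ in $\Lambda(\zeta')((t^{1/k}))$ and induces $w_{\nu,\lambda}$.

The images of the $y_j$ are the unique solution of the $\Delta$-stable linear system $\sum_j\sigma(\omega_j)y_j=t^{\lambda_\sigma}\ell_\sigma$. They are therefore $\Delta$-invariant. So $M(y)$ lands in $\mathbb Q(\zeta,\zeta')((t^{1/k}))$, and its residue field embeds in $\mathbb Q(\zeta,\zeta')$. ∎

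*Proof of Proposition 5.1.*

**A doubly transitive cover.** Let $Z$ be a smooth affine model of $\kappa$. It is geometrically integral. Choose distinct closed points $q_1,q_2\in Z$, and functions $\varphi^0=(\varphi^0_1,\dots,\varphi^0_\delta)$ that generate the maximal ideal of the local ring at each of them. Let $\mathcal W\subset\mathcal O(Z)$ be a finite-dimensional subspace containing $1$, these functions, and a set of algebra generators. Put
$$B=\mathcal W^\delta\cong\mathbb A^l,\qquad Z'=\{(q,\varphi)\in Z\times B:\varphi(q)=0\}.$$
Then $Z'$ is a vector bundle over $Z$ and has dimension $l$. The projection $Z'\to B$ is étale at $(q_1,\varphi^0)$ and $(q_2,\varphi^0)$. Set $L=\mathbb Q(Z')\supset\kappa$ and $M_1=\mathbb Q(B)$.

The complement of the diagonal in $Z'\times_BZ'$ is a vector bundle over the complement of the diagonal in $Z\times Z$, so it is irreducible. Hence the Galois group of $M_1$ acts doubly transitively on the set $\Sigma_1$ of $M_1$-embeddings of $L$. This is where geometric integrality is used.

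**The norm form.** Apply Lemma 5.2 to an open subset of $B$ over which $Z'$ is finite, étale and free. We obtain a subfield $M=\mathbb Q(U)=\mathbb Q(b_1,\dots,b_l)$ of $M_1$, and an open subset of $Z'$ that is finite, étale and free over $U$. Let $\omega_1,\dots,\omega_r$ be a basis of its coordinate ring over $\mathcal O(U)$. We use the notation of Lemma 5.3 for $L/M$, and put $\mathsf G=\operatorname{Gal}(\widetilde L/M)$.

The norm form $\prod_\sigma a_\sigma$ is irreducible in $M[y]$. Let $g\in\mathbb Q[b,y]$ be an irreducible polynomial proportional to it over $M$. The hyperplane $\{a_{\mathrm{id}}=0\}\subset\mathbb A^r_L$ maps birationally onto $\{g=0\}\subset\mathbb A^r_M$. So the function field of $\{g=0\}$ contains $\kappa$.

**The controlling valuations.** Embed $M_1$ in $\Omega=\mathbb Q(\zeta_1,\dots,\zeta_l)((t))$ by $\varphi=\varphi^0+t\zeta$. Extend this embedding to $\widetilde L$, and let $\nu_0$ be the induced valuation.

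Each $\sigma\in\Sigma_1\subset\Sigma$ is an $\overline\Omega$-point of $Z'$. Let $I$ be the set of those that specialize to $(q_1,\varphi^0)$. It is stable under $\operatorname{Gal}(\overline\Omega/\Omega)$. Hensel's lemma at the two étale points gives $\emptyset\ne I\ne\Sigma_1$.

By double transitivity, $\mathbb Q^{\Sigma_1}$ is the sum of the trivial representation and one nontrivial irreducible representation of $\operatorname{Gal}(\widetilde L/M_1)$. The vector $\mathbf 1_I$ has a nonzero component in each, so its translates span $\mathbb Q^{\Sigma_1}$. Since $\mathsf G$ is transitive on $\Sigma$,
$$\text{the }\mathsf G\text{-translates of }\mathbf 1_I\text{ span }\mathbb Q^\Sigma.\tag{5.1}$$

Let $T$ consist of the following valuations of $\mathbb Q(b,y)$:

- the negative of the total degree;
- $w_{\nu,0}$, for every valuation $\nu$ of $\widetilde L$ over a component of $\mathbb P^l\setminus U$;
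- $w_{\nu_0,\mathbf 1_I}$ and $w_{\nu_0,-\mathbf 1_I}$.

They are all unirational. For the third kind this is Lemma 5.3. For the second kind, the component is unirational, so the completion of $M$ along it embeds in some $\mathbb Q(\zeta)((t))$. Every $\nu$ over it arises by extending this embedding, and Lemma 5.3 applies again.

**$T$ controls $g$.** Let $F\in\mathbb Q[b,y,1/g]$ satisfy $w(F)\ge-m$ for all $w\in T$. Then $\deg F\le m$. Write $F=\sum_{\mu\in\mathbb Z^\Sigma}c_\mu a^\mu$, a finite sum with $c_\mu\in\widetilde L$.

Suppose $\nu$ lies over a prime divisor $\mathfrak p$ of $U$. By étaleness the matrix $(\sigma\omega_j)$ is invertible over $\mathcal O_\nu$. So $w_{\nu,0}$ restricts to the order along $\mathfrak p\times\mathbb A^r$, which is nonnegative on $F$. Thus $\nu(c_\mu)\ge0$ for all $\mu$.

Together with the valuations of the second kind, this shows that $c_\mu\in H^0(\widetilde P,mH)$. Here $\widetilde P$ is the normalization of $\mathbb P^l$ in $\widetilde L$, and $H$ is a fixed Cartier divisor.

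It follows that $\nu_0(c_\mu)\le C_1m$ whenever $c_\mu\ne0$. To see this, pull the effective divisor $\operatorname{div}c_\mu+mH$ back to a projective model on which $\nu_0$ is a divisor, and take its degree with respect to an ample class.

The valuations of the third kind now give $|\langle\mathbf 1_I,\mu\rangle|\le C_2m$ for all $\mu$ in the support of $F$. That support is $\mathsf G$-stable, because $F\in M(y)$. By (5.1), $|\mu_\sigma|\le C_3m$ for all such $\mu$ and all $\sigma$. Therefore $F$ has a pole of order at most $C_3m$ along $g$. ∎

*Proof of Theorem 2.3.* Write the system as $\operatorname{Div}\mathbb A^d\cup V$, with the hyperplane at infinity included in $V$. We induct on the number of members of $V$ that are not unirational. If there are none, §4 applies.

Otherwise let $v$ be such a member. Its residue field has positive transcendence degree. Choose $g\in\mathbb Q[y]$ and a controlling set $T$ for $\kappa(v)$ by Proposition 5.1. Choose $\xi_i=\psi_i+g^Na_i$ by Lemma 3.2. Pass to the cone (3.1), extending $v$ to $\tilde v=\operatorname{ord}_g|_{\widetilde K}$ and the other members of $V$ by Gauss extension.

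On $\widetilde K(y)=\mathbb Q(a,y)$, let $S'$ consist of:

- the prime divisors of affine $(a,y)$-space;
- the Gauss extensions to $\widetilde K(y)$ of $w_0$, $w_\infty$ and the members of $\widetilde V\setminus\{\tilde v\}$;
- the Gauss extensions to $\mathbb Q(y)(\xi)$ of the members of $T$.

We have $\mathbb Q[\xi,y,1/g]=\mathbb Q[a,y,1/g]$. So the first group contains an extension of each prime divisor of $\mathbb A^{d+1}$, and it contains $\operatorname{ord}_h$ for each irreducible $h\in\widetilde K[y]$ not dividing $g$. It also contains $\operatorname{ord}_g$, which extends $\tilde v$.

The third group controls $g$ over $\widetilde K$. Indeed, clear denominators in $\xi$ and apply Definition 2.1 to the coefficient of each monomial $\xi^\alpha$.

So $S'$ is an elementary cover of the cone. Its members outside the first group are absolutely irreducible, and fewer of them are non-unirational than in $V$. Induction finishes the proof. ∎

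## 6. Proofs of Theorems 1–3 and Corollary 4

*Proof of Theorem 1.* Let $V$ be the set of contracted divisors. Then $\operatorname{Div}Y\subset\operatorname{Div}\mathbb P^d\cup V$. Apply Theorem 2.3 and Proposition 2.4(2). ∎

*Proof of Theorem 2.* In both parts, sufficiency follows from Theorem 1.

Conversely, let $f:\overline M_{0,n}\dashrightarrow Y$ be a rational contraction over $\mathbb C$. Every line bundle on $\overline M_{0,n}$ is defined over $\mathbb Q$, because the boundary divisors generate the Picard group. For ample $A$ we have $Y=\operatorname{Proj}\bigoplus_mH^0(mf^*A)$. Hence $Y$ and $f$ are defined over $\mathbb Q$, and $Y$ has rational points. The injection $f^*$ on Picard groups is $\operatorname{Aut}(\mathbb C)$-equivariant. So $\operatorname{Aut}(\mathbb C)$ acts trivially on $\operatorname{Pic}Y$, and every prime divisor with $h^0=1$ is defined over $\mathbb Q$.

In case (1), the map $\pi f$ is given by a complete linear system on $\overline M_{0,n}$. So $\pi f$, and hence $\pi$, is defined over $\mathbb Q$ in suitable coordinates. Each exceptional prime divisor has $h^0=1$, so it is defined over $\mathbb Q$ too.

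In case (2), $Y$ is unirational, hence rational. Each $(-1)$-curve is defined over $\mathbb Q$ and contracts to a $\mathbb Q$-point. Repeating this, we reach a $\mathbb Q$-form of $\mathbb P^2$ or of a Hirzebruch surface, with a rational point and trivial Galois action on its Picard group. All its line bundles descend to $\mathbb Q$. So it is $\mathbb P^2_{\mathbb Q}$ or the projectivization of a rank two bundle on $\mathbb P^1_{\mathbb Q}$. ∎

*Proof of Theorem 3.* We apply Theorem 2.3 and Proposition 2.4(1) to suitable systems $S=\operatorname{Div}\mathbb P^d\cup V$.

(1) Let $V$ consist of the orders of vanishing $v_i$ along the given subvarieties. They are absolutely irreducible. If $H$ is a hyperplane containing none of the subvarieties, the graded pieces in question are $H^0(S,aH-\sum m_iv_i)$.

(2) If there is no nonconstant invariant, take $L$ anti-ample. Otherwise, for each generating subgroup $\gamma$, consider the order of $F(\gamma(s)x)$ at $s=\infty$. When $\gamma\cong\mathbb G_m$, consider also its order at $s=0$. These functions of $F$ are unirational valuations or are trivial. A polynomial is invariant exactly when they are all nonnegative on it.

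Let $V$ consist of the nontrivial ones together with the order $w_0$ at the origin. None of the former equals $w_0$ or $w_\infty=-\deg$, since they vanish on a homogeneous invariant of positive degree. Put $D(w_\infty)=1$, $D(w_0)=-1$, and $D=0$ elsewhere. Then $H^0(S,mD)$ is the space of homogeneous invariants of degree $m$.

(3) Take a birational model $Z\subset\mathbb P^d$ of codimension at least two. Let $V=\{\operatorname{ord}_Z\}$, and let $D$ be the indicator function of $\operatorname{ord}_Z$. Then $H^0(S,mD)=\mathbb Q$ for all $m\geq0$. The divisor $D'$ is nonzero and effective, and its components dominate $Z$. Any component works. It is geometrically irreducible, since distinct conjugate components would be linearly equivalent and would move. ∎

*Proof of Corollary 4.* Let $Y$ be the blow-up of $\mathbb P^2$ at the ten points $[u:u^2:u^3-1]$, where $u$ runs through the first ten primes $u_1,\dots,u_{10}$. These points lie on the nodal cubic $xyz=y^3-x^3$. Its strict transform $C\sim-K_Y$ has $C^2=-1$.

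No curve on $Y_{\mathbb C}$ is disjoint from $C$. The exceptional curves $E_i$ meet $C$. If a plane curve $\{F=0\}$ misses the node, the roots of $F(u,u^2,u^3-1)$ have product $1$. If its strict transform missed $C$, these roots would all be among the $u_i$, which is impossible.

By adjunction, every irreducible curve $B\ne C$ with $B^2<0$ therefore has $B^2=-1$ and $B\cdot C=1$. In particular $(B+C)^2=0$.

(1) The hyperplane $C^\perp\subset N^1(Y)_{\mathbb R}$ has signature $(1,9)$. Let $Q$ be the closed forward light cone in it, and let $D\in Q$. By the Hodge index theorem, $D$ is nonnegative on curves of nonnegative square. For negative $B\ne C$ we have $D\cdot B=D\cdot(B+C)\ge0$ by the same theorem. So $Q$ consists of nef classes. As $Q$ is self-dual in $C^\perp$, we get $\overline{\operatorname{Eff}}(Y)\cap C^\perp=Q$. Now apply Theorem 1.

For the other two parts put
$$e_1=C+E_9,\qquad e_2=C+E_{10},\qquad r_1=E_1-E_2,\qquad r_2=E_3-E_4.$$
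These classes lie in $C^\perp$. Their only nonzero products are $e_1\cdot e_2=1$ and $r_1^2=r_2^2=-2$.

(2) On $Y\times Y$ consider
$$L(x)=(e_1+2e_2+xr_1)\boxtimes(xe_1+xe_2+r_1+r_2),\qquad1\le x\le2.$$
The first factor lies in $Q$ exactly when $x\le\sqrt2$, and the second exactly when $x\ge\sqrt2$. So $L(\sqrt2)$ is nef, and for rational $x$ no positive multiple of $L(x)$ has a section.

On $\mathbb P(L(1)\oplus L(2))$, the sections of $\mathcal O(m)$ are $\bigoplus_{i+j=m}H^0(iL(1)+jL(2))$, which is zero for $m>0$. On the other hand, $\mathcal O(1)-L(1)$ and $\mathcal O(1)-L(2)$ are effective. Hence so is $\mathcal O(1)-L(\sqrt2)$, and $\mathcal O(1)$ is pseudoeffective. Theorem 1 applies to this projective bundle.

(3) For integers $x,y$, let $D(x,y)=e_1+ye_2+xr_1$. It has square $2(y-x^2)$ and meets $e_2$ positively. If $y<x^2$ it is not pseudoeffective. If $y\ge x^2$ it is nef, and Riemann–Roch gives $h^0\ge1+y-x^2$.

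If $y=x^2$, a nonzero moving part would be proportional to $D(x,y)$ by the Hodge index theorem. Its general member would then be disjoint from $C$, which is impossible. So $h^0(D(x,y))=1$ exactly when $y=x^2$.

On $Y^k$, the bundle $\boxtimes_iD(x_i,y_i)$ thus has $h^0=1$ exactly when $y_i=x_i^2$ for all $i$. Any Diophantine equation is equivalent to such equations together with affine linear ones. By the Davis–Putnam–Robinson–Matiyasevich theorem, solvability is undecidable already for one fixed $k$. The linear equations define the empty set or a computable coset of a subgroup of $\operatorname{Pic}(Y^k)$. Apply the fixed homomorphism $f^*$ given by Theorem 1 for $Y^k$. ∎

The idea of encoding Hilbert's tenth problem in the cohomology of line bundles is due to Lesieutre.

## 7. Zahariuc's question

We now work over $\mathbb C$. Let
$$\mathcal G=\operatorname{Spec}\mathbb C\Big[t,x_1,\dots,x_d,\prod_i(1+tx_i)^{-1}\Big]$$
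be the group scheme of [Z] over $\mathbb A^1$. Its fibre at $t=0$ is $\mathbb G_a^d$. Over $t\ne0$ it is the torus $\mathbb G_m^d$, with coordinates $u_i=1+tx_i$.

Let $(X,L)$ be a polarized normal toric variety of dimension $d$. An *additive degeneration* of $(X,L)$ is a flat projective family $\mathcal X\to\mathbb A^1$, with a $\mathcal G$-action and a relatively ample line bundle, such that:

- over $t\ne0$ it is equivariantly $X\times\mathbb G_m$, polarized by a power of $L$;
- $\mathcal X_0$ is integral and has a dense orbit with trivial stabilizer.

View $H^0(X,L^m)$ as a space of Laurent polynomials. Let $V_{m,j}$ be the subspace of those vanishing to order at least $j$ at $e$. Put
$$\mathcal R=\bigoplus_{m\ge0,\ j\in\mathbb Z}t^{-j}V_{m,j},\qquad \operatorname{gr}(X,L)=\mathcal R/t\mathcal R=\bigoplus_{m,j}V_{m,j}/V_{m,j+1}.$$

**Theorem 5.**

1. *$(X,L)$ has an additive degeneration if and only if $\operatorname{gr}(X,L)$ is finitely generated. The degeneration is then unique up to isomorphism, and equals $\operatorname{Proj}\mathcal R$.*
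2. *Let $R$ be a ring of invariants as in Theorem 3(2), or the section ring of a line bundle on a variety as in Theorem 1. Assume that some $R_m$ has dimension at least two. Then there are $(X,L)$ and integers $k,\mu$ such that $\operatorname{gr}_{m,j}=0$ for $j>m\mu$, and*
$$\bigoplus_m\operatorname{gr}_{m,m\mu}\cong\bigoplus_mR_{km}\otimes\mathbb C.$$
*If $R$ is not finitely generated, this $(X,L)$ has no additive degeneration. If it has one, the central fibre contains $\operatorname{Proj}R_{\mathbb C}$.*

Part (1) adapts the standard correspondence between test configurations and filtrations (see [BHJ]).

*Proof.* (1) Expanding at $e$ shows that $\sum_jt^{-j}F_j(1+tx)$ is regular along $t=0$ exactly when $\operatorname{ord}_eF_j\ge j$ for all $j$. Hence
$$\mathcal R_m=H^0(X,L^m)[t^{\pm1}]\cap\mathcal O(\mathcal G).\tag{7.1}$$

Let $\mathcal X$ be an additive degeneration. It is normal, since $\mathcal X_0$ is reduced and its complement is normal. The closure of the toric boundary meets $\mathcal X_0$ in a proper invariant closed subset. So the dense orbits of the fibres form an open subset of $\mathcal X$, which is a $\mathcal G$-torsor.

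This torsor is trivial. Indeed, on the étale site of $\mathbb A^1$, each factor of $\mathcal G$ is the kernel of the restriction of units to $t=0$. Its $H^1$ vanishes, because global units restrict onto $\mathbb C^*$ and $\operatorname{Pic}\mathbb A^1=0$.

After a translation we may thus assume that $\mathcal G\subset\mathcal X$ extends the standard inclusion over $t\ne0$. Since $\mathcal X_0$ is a principal prime divisor, (7.1) identifies the section ring of the polarization with a Veronese subring of the domain $\mathcal R$. So $\mathcal R$ is finitely generated and $\mathcal X=\operatorname{Proj}\mathcal R$.

Conversely, suppose $\operatorname{gr}(X,L)$ is finitely generated. Then so is $\mathcal R$, and $\operatorname{Proj}\mathcal R$ is flat and projective over $\mathbb A^1$. By (7.1) and the flatness of $\mathcal G$, each $\mathcal R_m$ is a subcomodule of $\mathcal O(\mathcal G)$. So $\mathcal G$ acts on $\operatorname{Proj}\mathcal R$, and there is an equivariant map $\mathcal G\to\operatorname{Proj}\mathcal R$.

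Taking initial forms at $e$ embeds $\operatorname{gr}(X,L)$ in the domain $\mathbb C[x][h]$, where $h$ records the degree $m$. For large $m$ the image contains $h^m,x_1h^m,\dots,x_dh^m$. So the central fibre is integral, and the map to it from $\mathbb G_a^d$ is injective and dominant.

(2) By Proposition 2.4, $R$ is the section ring of a divisor $D'$ on $\mathrm{Bl}_eX'$, with $X'$ toric. By Step 3 of §4, the valuation of the exceptional divisor $E$ is trivial on the original function field. So $E$ has coefficient zero in $D'$, and no nonzero section of $mD'$ vanishes along $E$.

Write $D'\sim D_0-\mu E$, where $D_0$ is a toric divisor with polytope $P$. Then $R_m$ is the space of Laurent polynomials supported in $mP$ with order at least $m\mu$ at $e$. Every nonzero element of it has order exactly $m\mu$.

Replace $D'$ by a multiple for which $P$ is a lattice polytope. Translate $P$ and pass to the quotient torus for which it is full-dimensional. This does not change orders of vanishing at $e$. The polarized toric variety of $P$ is the required $(X,L)$. The last two assertions follow because $\bigoplus_m\operatorname{gr}_{m,m\mu}$ is a quotient ring of $\operatorname{gr}(X,L)$. ∎

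For a weighted projective plane, part (1) says that an additive degeneration exists exactly when $\mathrm{Bl}_eX$ is a Mori dream space. For instance, $\mathbb P(7,15,26)$ has none, by [GK]. Theorem 5 gives a criterion and describes all additive degenerations, but it does not give a combinatorial list of the admissible polytopes. By part (2), the algebras whose finite generation such a list would decide have among their quotients, up to Veronese subrings, all the rings of invariants in Theorem 3(2).
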